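\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dv}{div}

\title{Spherical varieties are of cluster type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every complex spherical variety contains an open torus whose invariant volume form has no zeros on the variety. Thus every spherical variety is of cluster type. We deduce that the coordinate ring of every factorial affine spherical variety is an upper Laurent phenomenon algebra. This applies in particular to the Cox ring of every smooth complete spherical variety. The construction is explicit and uses no classification. For a simply connected semisimple group, it recovers the Berenstein--Fomin--Zelevinsky clusters of generalized minors.
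\end{abstract}

\maketitle

\section{Introduction}

Fomin and Zelevinsky \cite{FZ02} conjectured that the coordinate rings of a simply connected semisimple group $G$, of its base affine space, and of many other varieties related to $G$ are cluster algebras. For $G$ itself this is now settled. Qin and Yakimov \cite{QY} identified $\cO(G)$ with the upper cluster algebra of the seeds of \cite{BFZ05}. Oya \cite{Oya} and, in type $F_4$, Desmet and Dey \cite{DD} showed that cluster variables generate it. Other varieties have been treated one family at a time, a recent example being $\mathrm{SL}_n/\mathrm{SO}_n$ \cite{Ye}.

These varieties are all \emph{spherical}: they are normal, and a Borel subgroup of a connected reductive group acts on them with an open orbit. So are toric varieties, flag varieties, symmetric spaces, normal reductive monoids and wonderful varieties. The purpose of this article is to construct cluster structures on all spherical varieties at once.

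We use the notion of cluster structure that comes from birational geometry \cite{GHK15,Cor}. A normal variety is of \emph{cluster type} if it contains an open torus $(\C^\times)^n$ whose volume form $\dlog x_1\wedge\dots\wedge\dlog x_n$ has no zeros on the variety; see \cite{EFM,Mor}. This is much stronger than rationality. For example, the poles of the form give a log canonical anticanonical divisor.

\begin{theoA}\label{th:A}
Every spherical variety $X$ is of cluster type. In particular, there is a reduced divisor $D\sim -K_X$ such that $(X,D)$ is log canonical and $X\setminus D$ contains an open torus. The torus can be chosen to depend only on the open orbit of $X$.
\end{theoA}

The algebraic counterparts of these varieties are the Laurent phenomenon algebras, or LP algebras, of Lam and Pylyavskyy \cite{LP}. They are defined by seeds and mutations, like cluster algebras, but the exchange polynomials are arbitrary irreducible polynomials. Lam and Pylyavskyy proposed that they should occur as coordinate rings in Lie theory; see \cite{DaDu} for the Cayley plane.

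\begin{theoA}\label{th:B}
Let $X$ be an affine spherical variety such that $\cO(X)$ is factorial. Then $\cO(X)$ is an upper LP algebra, it equals the upper bound of each of its seeds, and every cluster variable is a prime element of $\cO(X)$. The same holds for the Cox ring of every complete spherical variety with torsion-free class group.
\end{theoA}

For $X=G$, our initial clusters include those of \cite{BFZ05}, so Theorem~\ref{th:B} extends the pattern of \cite{QY} from groups to spherical varieties. More generally, whenever the simple module $V(\rho)$ occurs in $\cO(X)$, there is an initial cluster of extremal weight vectors (Corollary~\ref{cor:minors}). Theorem~\ref{th:A} also brings every smooth spherical Fano variety within the scope of the mirror theorems of \cite{KY} and \cite{Joh} (Corollary~\ref{cor:fano}).

The exchange polynomials that we obtain need not be binomials (Example~\ref{ex:model}). We therefore do not claim that $\cO(X)$ is always a cluster algebra in the original sense of \cite{FZ02}. We also do not claim that it is generated by cluster variables.

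\subsection*{Strategy of the proof}
The open Borel orbit of $X$ is the product of a torus and an affine space $\C^N$. Inverting arbitrary coordinates on $\C^N$ gives a torus, but its volume form will in general vanish along the Borel-stable divisors. The problem is to choose the coordinates well.

For $X=G$ this is done with generalized minors, one for each fundamental weight. A general $X$ has no such functions. Our main observation is that the \emph{product} of the minors always has an analogue, as an anticanonical section, and that this product is all that is needed. There is a $G$-equivariant map
\[
\Psi\colon V(\rho)\otimes V(\rho)\longrightarrow H^0(X,\omega_X^{-1}).
\]
Keep a highest weight vector in the first factor, and move an extremal vector in the second factor along a reduced word. This gives sections $\sigma_0,\dots,\sigma_N$. All Dynkin labels of $\rho$ are $1$, so $\sigma_k$ is linear in the $k$-th coordinate of $\C^N$, with slope $\sigma_{k-1}$ up to sign. Hence the ratios $\sigma_k/\sigma_0$ are coordinates on a torus. Their Jacobian telescopes, and the volume form is $1/\sigma_N$.

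Several ingredients have a history. The section $\sigma_0$ is the usual Borel-semi-invariant anticanonical section \cite{Bri97}. The map $\Psi$ comes from a Parthasarathy--Ranga Rao--Varadarajan component \cite{PRV}. The idea of producing anticanonical sections from $V(\rho)\otimes V(\rho)$ is borrowed from Mathieu's canonical Frobenius splittings (\cite{Mat}, \cite[Chapter 4]{BK}), where the Steinberg module plays this role. The triangular change of variables is modelled on the one for flag minors. The passage to Theorem~\ref{th:B} combines the description of mutation by blow-ups \cite{GHK15,Cor} with the codimension two arguments of \cite{BFZ05,GLS13}.

\section{Preliminaries and Background}

\noindent We work over $\C$. Let $G$ be a connected reductive group with Borel subgroup $B$, maximal torus $T\subseteq B$, positive roots $\Phi^+$, simple roots $\alpha_i$ and Weyl group $W$ with longest element $w_0$. After passing to a finite cover, we assume that $G$ is the product of a torus and a simply connected semisimple group $G'$. The half-sum $\rho$ of the positive roots is then a character of $T$.

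We write $V(\lambda)$ for the simple module of highest weight $\lambda$, and fix a highest weight vector $v_\rho\in V(\rho)$. For $\beta\in\Phi^+$, choose root vectors $e_{\pm\beta}$ with $[e_\beta,e_{-\beta}]=\beta^\vee$ and put $u_\beta(t)=\exp(te_\beta)$.

\subsection*{Spherical varieties}
Let $X$ be a spherical $G$-variety of dimension $n$. Let $X^\circ$ be its open $B$-orbit, and let $P\supseteq B$ be the stabilizer of $X^\circ$ in $G$, with unipotent radical $U_P$. The local structure theorem (\cite{BLV}, \cite[Section 4]{Tim}) states that there are a Levi subgroup $L$ of $P$ and a closed $L$-orbit $Z\subseteq X^\circ$ such that $[L,L]$ acts trivially on $Z$ and the action map
\begin{equation}\label{eq:lst}
U_P\times Z\longrightarrow X^\circ
\end{equation}
is an isomorphism. Conjugating by $U_P$, we may assume that $T\subseteq L$. After choosing a base point, $Z$ is a quotient torus of the connected center of $L$. Let $\Omega_Z$ be a non-zero invariant volume form on $Z$.

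Put $N=\dim U_P$ and $r=\dim Z$, so that $n=N+r$. Let $w_L$ be the longest element of the Weyl group of $L$. The sum of the roots of $U_P$ is
\[
\kappa=\rho+w_L\rho .
\]
We write $H^0(X,\omega_X^{-1})$ for the space of sections of the top exterior power of the tangent bundle of the smooth locus of $X$. It is a rational $G$-module.

\subsection*{Logarithmic forms}
Let $K$ be the function field of an $n$-dimensional variety. Let $\nu$ be the valuation of a prime divisor on a normal model of $K$, with valuation ring $O$. We write $\ord_\nu$ for the order of a rational $n$-form along this divisor. The following facts are standard.

\begin{lemma}\label{lem:log}
\leavevmode
\begin{enumerate}
\item If $y_1,\dots,y_c\in K^\times$ and $y_{c+1},\dots,y_n\in O$, then
\[
\ord_\nu(\dlog y_1\wedge\dots\wedge\dlog y_c\wedge dy_{c+1}\wedge\dots\wedge dy_n)\geq-1.
\]
\item Let $A\subseteq O$ be the coordinate ring of a smooth affine model of $K$ with a nowhere vanishing $n$-form $\omega$. Let $\mathfrak p=\{a\in A\mid \nu(a)>0\}$, and let $y_1,\dots,y_c$ be a regular system of parameters of $A_{\mathfrak p}$. Then
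\[
\ord_\nu\omega\geq \nu(y_1)+\dots+\nu(y_c)-1\geq c-1 .
\]
If $c=1$, then $O=A_{\mathfrak p}$ and $\ord_\nu\omega=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi$ be a uniformizer of $O$. Each $\dlog y_i$ is the sum of a regular form and an integer multiple of $d\pi/\pi$, which proves (1). For (2), lift a transcendence basis of the residue field of $A_{\mathfrak p}$ to $y_{c+1},\dots,y_n\in A_{\mathfrak p}$. Then $\omega$ is a unit times $dy_1\wedge\dots\wedge dy_n$, and the inequality follows from (1). If $c=1$, then $A_{\mathfrak p}$ is a discrete valuation ring of $K$ dominated by $O$, so the two rings agree.
\end{proof}

\subsection*{Laurent phenomenon algebras}
We recall the definitions of \cite[Section 2]{LP}. Let $S$ be a factorial coefficient ring. A \emph{seed} $\Sigma$ consists of algebraically independent elements $x_1,\dots,x_m$ over $S$ and \emph{exchange polynomials} $F_1,\dots,F_m\in S[x_1,\dots,x_m]$. Each $F_k$ must be irreducible, independent of $x_k$, and not divisible by any $x_j$. Put
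\[
\widehat F_k=F_k\prod_{j\neq k}x_j^{-a_{jk}},
\]
where $a_{jk}$ is the largest power of $F_j$ that divides the Laurent polynomial $F_k|_{x_j\leftarrow F_j/y}$, with $y$ a new variable.

The \emph{mutation} $\mu_k$ replaces $x_k$ by $x_k'=\widehat F_k/x_k$. It does not change the exchange polynomials that are independent of $x_k$. If $F_j$ depends on $x_k$, then $a_{jk}=0$ \cite[Lemma 2.7]{LP}, and one forms
\begin{equation}\label{eq:Gj}
G_j=F_j\big|_{x_k\leftarrow (\widehat F_k|_{x_j\leftarrow0})/x_k'} .
\end{equation}
The new exchange polynomial $F_j'$ is obtained from $G_j$ by removing all common factors with $\widehat F_k|_{x_j\leftarrow 0}$ and multiplying by a Laurent monomial in the new variables other than $x_j$. The monomial is chosen so that $F_j'$ is a polynomial not divisible by any variable. By \cite[Proposition 2.15]{LP}, $F_j'$ is irreducible, so $\mu_k\Sigma$ is a seed. Mutation is defined up to units of $S$.

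Write $\cL(\Sigma)=S[x_1^{\pm1},\dots,x_m^{\pm1}]$. The \emph{upper bound} of $\Sigma$ is $\cL(\Sigma)\cap\bigcap_k\cL(\mu_k\Sigma)$. The \emph{upper LP algebra} is the intersection of the rings $\cL(\Sigma')$ over all seeds $\Sigma'$ obtained from $\Sigma$ by mutations; see \cite{DL,Dai}. The \emph{cluster variables} are the variables of these seeds.

\section{Main results}

Let $X$ be a spherical variety, with the notation of the previous section. We begin with the section $\sigma$ and the map $\Psi$.

\begin{lemma}\label{lem:sigma}
There is a section $\sigma\in H^0(X,\omega_X^{-1})$ which is a $P$-eigenvector of weight $\kappa$, is nowhere zero on $X^\circ$, and vanishes on every $B$-stable prime divisor. If $t_1,\dots,t_N$ are coordinates on $U_P\cong\C^N$ that vanish at the identity, then
\[
\langle\,\Omega_Z\wedge dt_1\wedge\dots\wedge dt_N,\ \sigma\,\rangle
\]
is a non-zero constant on $X^\circ$.
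\end{lemma}

\begin{proof}
Choose a basis $\xi_1,\dots,\xi_N$ of $\mathrm{Lie}(U_P)$. Choose $\eta_1,\dots,\eta_r$ in the center of $\mathrm{Lie}(L)$ that map to a basis of $\mathrm{Lie}(Z)$. Let $\sigma$ be the wedge product of the $n$ vector fields that these elements define on $X$.

The span of the $\xi_i$ and $\eta_j$ is stable under the adjoint action of $P$, which has determinant $\kappa$ on it. So $\sigma$ is a $P$-eigenvector of weight $\kappa$. By \eqref{eq:lst}, the vector fields form a basis of $T_zX$ for $z\in Z$. Hence $\sigma$ has no zeros on the $P$-orbit $X^\circ$. They come from $\mathrm{Lie}(B)$, so they are tangent to every $B$-stable prime divisor, and $\sigma$ vanishes there.

The displayed pairing is an invertible function on $\C^N\times Z$, so it does not depend on the $t_i$. Along $Z$, the $\eta_j$ are invariant vector fields on $Z$, and the $\xi_i$ are constant linear combinations of the $\partial/\partial t_i$. Therefore the pairing is constant.
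\end{proof}

Fix a non-zero vector $v_0\in V(\rho)$ of weight $w_L\rho$. We call a $G$-equivariant linear map
\[
\Psi\colon V(\rho)\otimes V(\rho)\to H^0(X,\omega_X^{-1})
\]
\emph{admissible} if $\Psi(v_\rho\otimes v_0)=\sigma$.

\begin{lemma}\label{lem:psi}
There is an admissible map whose image is the submodule generated by $\sigma$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:sigma}, this submodule is $V(\kappa)$, with highest weight vector $\sigma$. Let $P^-$ be the parabolic subgroup opposite to $P$ with Levi subgroup $L$, and let $\mathfrak u^-$ be the Lie algebra of its unipotent radical. The quotient $V_L=V(\rho)/\mathfrak u^-V(\rho)$ is the simple $L$-module of highest weight $\rho$. The images of $v_\rho$ and $v_0$ are its highest and lowest weight vectors.

As an $[L,L]$-module, $V_L$ has all Dynkin labels equal to $1$, so it is self-dual. Its invariant bilinear form pairs the highest and lowest weight vectors non-trivially. Pulling the form back gives a linear function $\ell$ on $V(\rho)\otimes V(\rho)$ with $\ell(v_\rho\otimes v_0)\neq0$. This function is a $P^-$-eigenvector of weight $-(\rho+w_L\rho)=-\kappa$, so it generates a copy of $V(\kappa)^*$.

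Dually, we obtain a $G$-equivariant surjection $V(\rho)\otimes V(\rho)\to V(\kappa)$ that does not kill $v_\rho\otimes v_0$. This vector has weight $\kappa$, so its image is a non-zero multiple of $\sigma$. It remains to rescale.
\end{proof}

From now on, $\Psi$ is any admissible map. Choose simple reflections $s_{i_1},\dots,s_{i_N}$ with $w_Ls_{i_1}\cdots s_{i_N}$ equal to the longest element of $W$. For $0\leq k\leq N$ put $\tau_k=w_Ls_{i_1}\cdots s_{i_k}$, and for $k\geq1$ put $\beta_k=\tau_{k-1}\alpha_{i_k}$. The standard description of inversion sets shows that $\beta_1,\dots,\beta_N$ are the roots of $U_P$, and that
\begin{equation}\label{eq:inv}
\Phi^+\cap\tau_k\Phi^+=\{\beta_{k+1},\dots,\beta_N\}.
\end{equation}
Starting from $v_0$, define
\[
v_k=e_{-\beta_k}v_{k-1},\qquad \sigma_k=\Psi(v_\rho\otimes v_k),\qquad h_k=\sigma_k/\sigma\in\cO(X^\circ).
\]
Thus $\sigma_0=\sigma$ and $h_0=1$. We identify $\C^N\times Z$ with $X^\circ$ by
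\[
(t_1,\dots,t_N,z)\longmapsto u_{\beta_N}(t_N)\cdots u_{\beta_1}(t_1)\cdot z .
\]

\begin{prop}\label{prop:tri}
For $1\leq k\leq N$, the vector $v_k$ is non-zero of weight $\tau_k\rho$, and there is $p_k\in\cO(Z)[t_1,\dots,t_{k-1}]$ such that
\[
h_k=p_k-t_k\,h_{k-1}.
\]
\end{prop}

\begin{proof}
Suppose that $v_{k-1}$ is non-zero of weight $\tau_{k-1}\rho$. It is killed by $e_\beta$ for all $\beta\in\Phi^+\cap\tau_{k-1}\Phi^+$, and in particular by $e_{\beta_k}$. Moreover,
\[
\langle\tau_{k-1}\rho,\beta_k^\vee\rangle=\langle\rho,\alpha_{i_k}^\vee\rangle=1 .
\]
So $v_{k-1}$ and $v_k$ span the two-dimensional module of the $\mathfrak{sl}_2$ attached to $\beta_k$. Hence $v_k$ is non-zero of weight $\tau_{k-1}\rho-\beta_k=\tau_k\rho$, and $e_{\beta_k}v_k=v_{k-1}$. By \eqref{eq:inv}, $e_{\beta_j}v_k=0$ for $j>k$.

The group $U_P$ fixes both $v_\rho$ and $\sigma$. Applying $\Psi$ and dividing by $\sigma$, we get
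\[
u_{\beta_j}(t)\cdot h_k=h_k\quad(j>k),\qquad u_{\beta_k}(t)\cdot h_k=h_k+t\,h_{k-1}.
\]
Let $x\in X^\circ$ have coordinates $(t_1,\dots,t_N,z)$, and put $y=u_{\beta_{k-1}}(t_{k-1})\cdots u_{\beta_1}(t_1)\cdot z$. The first relation gives $h_{k-1}(x)=h_{k-1}(y)$, and both relations together give
\[
h_k(x)=h_k(u_{\beta_k}(t_k)\cdot y)=h_k(y)-t_k\,h_{k-1}(y).
\]
We take $p_k=h_k(y)$.
\end{proof}

In particular, $v_N$ is a lowest weight vector. So the section $\sigma_N$ does not depend, up to a scalar, on the choice of $i_1,\dots,i_N$.

\begin{theorem}\label{th:torus}
The open set $\TT=\{x\in X^\circ\mid h_1(x)\cdots h_N(x)\neq0\}$ is a torus, the map
\[
(z,h_1,\dots,h_N)\colon\TT\longrightarrow Z\times(\C^\times)^N
\]
being an isomorphism. Its volume form $\Omega=\Omega_Z\wedge\dlog h_1\wedge\dots\wedge\dlog h_N$ satisfies
\[
\dv(\Omega)=-\dv(\sigma_N)
\]
on $X$. In particular, $\Omega$ has no zeros on $X$.
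\end{theorem}

\begin{proof}
By Proposition~\ref{prop:tri}, the formulas $t_k=(p_k-h_k)/h_{k-1}$, applied for $k=1,\dots,N$ in turn, define an inverse morphism.

By the same proposition, $dh_k\equiv-h_{k-1}\,dt_k$ modulo $dt_1,\dots,dt_{k-1}$ and one-forms pulled back from $Z$. Therefore
\[
\Omega=(-1)^N\prod_{k=1}^N\frac{h_{k-1}}{h_k}\;\Omega_Z\wedge dt_1\wedge\dots\wedge dt_N
=\frac{(-1)^N}{h_N}\;\Omega_Z\wedge dt_1\wedge\dots\wedge dt_N .
\]
Since $\sigma_N=h_N\sigma$, Lemma~\ref{lem:sigma} shows that $\langle\Omega,\sigma_N\rangle$ is a non-zero constant. This holds on the dense set $\TT$, hence on the smooth locus of $X$. As $X$ is normal, the equality of divisors follows. Finally, $\dv(\sigma_N)$ is effective because $\sigma_N$ is a regular section.
\end{proof}

\begin{cor}[= Theorem~\ref{th:A}]\label{cor:A}
The variety $X$ is of cluster type. The divisor $D=\dv(\sigma_N)$ is reduced, anticanonical and disjoint from $\TT$, and $(X,D)$ is log canonical. If $\Psi$ is as in Lemma~\ref{lem:psi}, then $\TT$ depends only on the open $G$-orbit and on the choices made there, and $D$ contains every $G$-stable prime divisor.
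\end{cor}

\begin{proof}
The first assertion is Theorem~\ref{th:torus}, and $\sigma_N=h_N\sigma$ has no zeros on $\TT$. By Lemma~\ref{lem:log}(1), $\Omega$ has at most a simple pole along any prime divisor on any normal model of $X$. Thus $D$ is reduced. Since $\dv(\Omega)+D=0$, the discrepancy of a divisor $E$ over $X$ is $\ord_E\Omega\geq-1$. So $(X,D)$ is log canonical.

The decomposition \eqref{eq:lst}, the section $\sigma$ and the module that it generates are all determined on the open $G$-orbit. The section $\sigma$ vanishes on every $G$-stable prime divisor, and hence so does every element of that module.
\end{proof}

We now turn to coordinate rings. The next proposition and theorem involve no group action. Let $R$ be a finitely generated factorial $\C$-domain of dimension $n$. We call a tuple $\bx=(x_1,\dots,x_n)$ in $R$ a \emph{chart} if
\begin{itemize}
\item each $x_i$ is a unit or a prime, and the primes are pairwise non-associate;
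\item $R[(x_1\cdots x_n)^{-1}]$ equals the Laurent polynomial ring $\Lambda=\C[x_1^{\pm1},\dots,x_n^{\pm1}]$;
\item the form $\Omega=\dlog x_1\wedge\dots\wedge\dlog x_n$ has no zeros on $\Spec R$.
\end{itemize}
If $x_k$ is prime, let $\nu_k$ be the $x_k$-adic valuation of $R$ and let $O_k=R_{(x_k)}$. By Lemma~\ref{lem:log}(1), $\ord_{\nu_k}\Omega$ is $0$ or $-1$. We call $x_k$ \emph{mutable} if it is prime and this order is $0$, and \emph{frozen} otherwise. Let $S$ be the ring generated over $\C$ by the frozen $x_i$ and the inverses of those $x_i$ that are units.

\begin{prop}\label{prop:local}
Let $\bx$ be a chart.
\begin{enumerate}
\item If $x_k$ is a frozen prime, then $O_k=\C[x_1,\dots,x_n]_{(x_k)}$.
\item If $x_k$ is mutable, there is an irreducible polynomial $F_k$ in the variables $x_j$ $(j\neq k)$ that is divisible by $x_k$ in $R$. It is unique up to a scalar and is not a multiple of a variable. Moreover, if
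\[
y_k=F_k/x_k,\qquad \Lambda_k=\C[y_k^{\pm1},\ x_j^{\pm1}\ (j\neq k)],
\]
then $O_k$ is the localization of $\Lambda_k$ at the prime $(F_k)$.
\item The mutable variables and the $F_k$ form a seed $\Sigma(\bx)$ over $S$. For each mutable $x_k$, replacing $x_k$ by $x_k'=\widehat F_k/x_k$ gives a chart $\bx'$ with the same frozen variables, and $\Sigma(\bx')=\mu_k\Sigma(\bx)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $x_k$ be prime. We apply Lemma~\ref{lem:log}(2) to $A=\C[x_1,\dots,x_n]$ and
\[
\omega=dx_1\wedge\dots\wedge dx_n=x_1\cdots x_n\,\Omega .
\]
The ideal $\mathfrak p=A\cap x_kR$ contains $x_k$ and no other variable. If $x_k$ is frozen, then $\ord_{\nu_k}\omega=0$. So $\mathfrak p$ has height $1$, which proves (1).

If $x_k$ is mutable, then $\ord_{\nu_k}\omega=1$, so $\mathfrak p$ has height exactly $2$. Thus $\mathfrak p=(x_k,F_k)$ for an irreducible polynomial $F_k$ in the other variables, which is unique up to a scalar and is not a multiple of a variable. The elements $x_k$ and $F_k$ are regular parameters of $A_{\mathfrak p}$, so the lemma gives $\nu_k(F_k)=1$. Hence $\nu_k(y_k)=0$ and $\Lambda_k\subseteq O_k$. Since $F_k$ does not involve $x_k$, the invariant volume form of the torus $\Spec\Lambda_k$ is $\pm\Omega$. This form has order $0$ at $\nu_k$. Applying Lemma~\ref{lem:log}(2) to $\Lambda_k$, we see that $O_k$ is the localization of $\Lambda_k$ at a prime of height $1$. This prime contains $F_k$, which proves (2).

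We now prove (3). By (2), $\Sigma(\bx)$ is a seed. Fix a mutable $x_k$, and let $x_j$ be prime with $j\neq k$. If $x_j$ is frozen, then $\nu_j(F_k)=0$ by (1). If $x_j$ is mutable, then $x_j=F_j/y_j$, and (2) shows that $\nu_j(F_k)$ is the exponent $a_{jk}$ in the definition of $\widehat F_k$. Consequently, $x_k'$ has valuation $0$ at every prime among $x_1,\dots,x_n$. In $\Lambda$ it is associate to the prime $F_k$. As $R$ is factorial, $x_k'$ is a prime element of $R$, not associate to any $x_j$.

Let $R_k$ be obtained from $R$ by inverting all $x_j$ with $j\neq k$, so that $R_k=\Lambda\cap O_k$. We have $\Lambda[F_k^{-1}]=\Lambda_k[F_k^{-1}]$, and therefore, by (2),
\[
R_k\subseteq\Lambda_k[F_k^{-1}]\cap(\Lambda_k)_{(F_k)}=\Lambda_k .
\]
Since $y_k\in R_k$, it follows that $R_k[y_k^{-1}]=\Lambda_k$. Now $x_k'$ is $y_k$ times a Laurent monomial in the $x_j$ with $j\neq k$. So $\bx'$ is a chart, with volume form $-\Omega$. In particular, each $x_j$ with $j\neq k$ remains frozen or mutable as before. The divisor of $x_k'$ meets $\Spec\Lambda$, where $\Omega$ has neither zeros nor poles, so $x_k'$ is mutable.

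It remains to compare the exchange polynomials. We use the uniqueness in (2) for the chart $\bx'$. The polynomial $F_k$ is divisible by $x_k'$, so it is the polynomial attached to $x_k'$. Similarly, if $F_j$ does not involve $x_k$, it is still the polynomial attached to $x_j$.

Suppose that $F_j$ involves $x_k$. Then $\nu_j(F_k)=a_{jk}=0$. So $E=\widehat F_k|_{x_j\leftarrow0}$ is congruent to $\widehat F_k=x_kx_k'$ modulo $x_jO_j$, and it is a unit of $O_j$. Hence $x_k\equiv E/x_k'$, and \eqref{eq:Gj} gives
\[
G_j\equiv F_j\equiv0\pmod{x_jO_j}.
\]
The factors of $E$ and the variables of $\bx'$ other than $x_j$ are units of $O_j$. So the polynomial $F_j'$ of the mutation rule also lies in $x_jO_j$. It is irreducible and does not involve $x_j$. By uniqueness, it is the polynomial attached to $x_j$ in $\bx'$, up to a unit of $S$.
\end{proof}

\begin{theorem}\label{th:lp}
If $R$ has a chart $\bx$, then $R$ is the upper LP algebra of $\Sigma(\bx)$. It equals the upper bound of every seed obtained from $\Sigma(\bx)$ by mutations, and all cluster variables are prime in $R$.
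\end{theorem}

\begin{proof}
By Proposition~\ref{prop:local}(3), every such seed $\Sigma$ comes from a chart. In particular, its variables are prime. By Proposition~\ref{prop:local}(1), $\cL(\Sigma)$ is the ring obtained from $R$ by inverting the mutable variables of this chart. So $R\subseteq\cL(\Sigma)$ for all $\Sigma$.

Conversely, let $f$ lie in the upper bound of $\Sigma$. Since $f\in\cL(\Sigma)$, its only possible poles are along the mutable variables $x_k$ of $\Sigma$. Since $f\in\cL(\mu_k\Sigma)$, and $x_k$ divides no variable of $\mu_k\Sigma$, it has no pole along $x_k$. Hence $f\in R$.
\end{proof}

\begin{cor}[= Theorem~\ref{th:B}]\label{cor:B}
Let $X$ be an affine spherical variety such that $R=\cO(X)$ is factorial. Then $R$ has a chart, so the conclusions of Theorem~\ref{th:lp} hold. The primes of this chart are the equations of the $B$-stable prime divisors and of the components of $\dv(\sigma_1),\dots,\dv(\sigma_N)$. The frozen primes are the equations of the components of $\dv(\sigma_N)$.

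The Cox ring of a complete spherical variety with torsion-free class group is a ring of this form.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:sigma} and Theorem~\ref{th:torus}, the prime divisors in $X\setminus\TT$ are exactly those listed. Let $q_1,\dots,q_s\in R$ be their equations. As $\TT$ is affine, its complement has pure codimension one. So $\cO(\TT)=R[(q_1\cdots q_s)^{-1}]$, and
\[
\mathbb Z^n\cong\cO(\TT)^\times/\C^\times=(R^\times/\C^\times)\times q_1^{\mathbb Z}\times\dots\times q_s^{\mathbb Z}.
\]
Complete $q_1,\dots,q_s$ to a basis of this group by units of $R$. The resulting tuple is a system of coordinates on $\TT$, whose volume form is a scalar multiple of $\Omega$. By Theorem~\ref{th:torus}, it is a chart with the stated frozen primes.

The Cox ring of a complete spherical variety is finitely generated, and it is factorial when the class group is torsion-free. Its spectrum is spherical under the product of $G$ and the torus that defines the grading; see \cite{Bri07} and \cite[Section 4.5]{ADHL}.
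\end{proof}

A smooth complete spherical variety is rational, so its class group is torsion-free and Corollary~\ref{cor:B} applies to its Cox ring. We next describe a situation in which the initial cluster consists of analogues of generalized minors.

\begin{cor}\label{cor:minors}
In Corollary~\ref{cor:B}, assume that $V(\rho)$ occurs in $R$ as a $G'$-module. Then $\Psi$ can be chosen so that every prime of the chart is a $W$-translate of the equation of a $B$-stable prime divisor. In particular, it is an extremal weight vector.
\end{cor}

\begin{proof}
Let $f\in R$ be a $B$-eigenvector of $G'$-weight $\rho$. Its prime factors are $B$-eigenvectors with dominant weights, and we discard those of $G'$-weight zero. Then $f$ is squarefree, because all Dynkin labels of $\rho$ are $1$. The divisor of $f$ is $P$-stable, so $f$ is a $P$-eigenvector. As $\rho$ is regular, $P=B$ and $\kappa=2\rho$.

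Since $R$ is factorial, $H^0(X,\omega_X^{-1})$ is a free $R$-module of rank one. A generator $\theta$ is a $G$-eigenvector, because the units on $G\times X$ are products of characters of $G$ and units on $X$. By Lemma~\ref{lem:sigma}, $\sigma$ vanishes on the divisor of $f$. So $\sigma=f'f\theta$, where $f'\in R$ is a $B$-eigenvector of $G'$-weight $\rho$.

Let $\psi,\psi'\colon V(\rho)\to R$ be the $G'$-equivariant maps that send $v_\rho$ to $f$ and $f'$, and take $v_0=v_\rho$. The center of $G$ fixes $\sigma$, so
\[
\Psi(a\otimes b)=\psi'(a)\,\psi(b)\,\theta
\]
is $G$-equivariant and admissible. Up to a scalar, $\sigma_k=f'\cdot(\dot\tau_kf)\,\theta$, where $\dot\tau_k\in G'$ represents $\tau_k$. The claim follows from Corollary~\ref{cor:B}.
\end{proof}

\begin{example}\label{ex:group}
Let $G$ be simply connected and semisimple, and let $G\times G$ act on $X=G$. Write $\omega_i$ for the fundamental weights. Corollary~\ref{cor:minors} applies with
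\[
f=f'=\Delta_{w_0\rho,\rho}=\prod_i\Delta_{w_0\omega_i,\omega_i}.
\]
Let $(a_k,b_k)$ run over the prefixes of a reduced word for $(w_0,w_0)$ in $W\times W$. The chart consists of the generalized minors $\Delta_{a_kw_0\omega_i,\,b_k\omega_i}$. The frozen variables are $\Delta_{w_0\omega_i,\omega_i}$ and $\Delta_{\omega_i,w_0\omega_i}$. These are the initial clusters of \cite{BFZ05} for the open double Bruhat cell.
\end{example}

\begin{example}\label{ex:model}
Let $X=\mathrm{SL}_3/\mathrm{SL}_2$, the quadric $a_1b_1+a_2b_2+a_3b_3=1$. Corollary~\ref{cor:minors} applies with $f=f'=a_1b_3$. For the word $(1,2,1)$, the translates $\dot\tau_kf$ are $a_1b_3$, $a_2b_3$, $a_2b_1$ and $a_3b_1$, up to scalars. So the chart is $(a_1,b_3,a_2,b_1,a_3)$, and only $a_2$ is mutable. Its exchange relation is the trinomial relation
\[
a_2b_2=1-a_1b_1-a_3b_3 .
\]
\end{example}

Our last corollary concerns mirror symmetry.

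\begin{cor}\label{cor:fano}
Let $X$ be a smooth spherical Fano variety, and let $D=\dv(\sigma_N)$. Then $X\setminus D$ is a smooth affine log Calabi--Yau variety that contains an open torus.
\end{cor}

\begin{proof}
The divisor $D$ is ample, so $X\setminus D$ is affine. It contains $\TT$, and $\Omega$ is regular and nowhere zero on it. Let $(Y,D_Y)$ be a simple normal crossings compactification of $X\setminus D$. By Lemma~\ref{lem:log}(1), the divisor $\dv(\Omega)+D_Y\sim K_Y+D_Y$ is effective, and it is supported on $D_Y$. This is the definition of log Calabi--Yau used in \cite{Joh}.
\end{proof}

\begin{remark}
Smooth affine log Calabi--Yau varieties containing a torus are those for which Keel and Yu \cite{KY} construct a mirror algebra with a theta basis. Together with Corollary~\ref{cor:A}, Corollary~\ref{cor:fano} also verifies the hypotheses of \cite[Theorem 1.1]{Joh}. That theorem then gives, for every smooth spherical Fano variety $X$, an element of the intrinsic mirror algebra of $X\setminus D$ whose classical period is the regularized quantum period of $X$.
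\end{remark}

\begin{remark}
For a fixed $\Psi$, the divisor $D$, and hence the frozen variables, do not depend on the reduced word. We do not know whether the seeds attached to different words are always related by mutations. We also do not know for which $X$ some admissible $\Psi$ gives a cluster algebra in the sense of \cite{FZ02}.
\end{remark}

\end{document}
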